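# Integral mirror symmetry for dual fans

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two toric Landau–Ginzburg models attached to a pair of semiprojective dual simplicial stacky fans have isomorphic topological K-theory over $\mathbb Z$. The isomorphism is an explicit Fourier transform. It exchanges monodromy with tensoring by line bundles, in both directions at once. In particular $K^k(Z)\cong K^{k+n}(Z')$, torsion included, for every Batyrev–Borisov mirror pair of dimension $n$. We obtain the corresponding results for Berglund–Hübsch–Krawitz pairs and for toric complete intersections of any Kodaira dimension.

## 1. Introduction

### 1.1 Known results

Clarke [Cl] showed that the standard toric mirror constructions all come from *dual fans*. He asked how far the invariants of the two resulting models match, and whether they depend only on the rays of the fans.

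The answer is known for Hodge numbers. Harder and Lee [HL] proved the duality of orbifold irregular Hodge numbers for convex dual fans, extending [BB] and [Kr]. Wang [Wa] treats non-simplicial data and proves independence of the crepant subdivision.

Over $\mathbb Z$, mirror Calabi–Yau $n$-folds are expected to satisfy
$$K^k(Z)\cong K^{k+n}(Z'),$$
with monodromy corresponding to tensoring by line bundles. Treumann [Tr, §§1, 3] states this as an open problem. The best earlier results that I know are the following.

* Batyrev and Kreuzer [BK] matched the torsion in cohomology for hypersurface threefolds, using a computation over all 473,800,776 four-dimensional reflexive polytopes.
* Treumann [Tr] proved the isomorphism for certain flat threefolds. Gross [Gr] studied the integral cohomology of threefolds assumed to carry suitable dual torus fibrations.
* Iritani [Ir] matched integral structures and monodromy for weak Fano toric orbifolds. For Batyrev hypersurfaces he matched the ambient part of the K-group, modulo torsion, with a lattice of vanishing cycles.
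* For Berglund–Hübsch pairs, Ebeling and Gusein-Zade [EG] matched the orbifold Euler characteristics and monodromy zeta functions of the Milnor fibres.

Homological mirror symmetry is known for very affine hypersurfaces [GS] and for many Batyrev pairs [GHHPS]. For compact pairs it is not known to imply the statement above, because recovering $K^*(Z)$ from the Fukaya category is itself conjectural [Tr, §3].

### 1.2 The main theorem

Let $N,M$ be dual lattices of rank $d$. Put $T=N_{\mathbb R}/N\subset T_{\mathbb C}=N\otimes\mathbb C^*$, $T'=M_{\mathbb R}/M$ and $e(t)=\exp(2\pi\sqrt{-1}\,t)$.

A *stacky fan* in $N$ is a simplicial fan with a nonzero lattice vector $a_i$, $i\in I$, on each ray. We identify it with a simplicial complex $\Sigma$ on $I$. It is *semiprojective* if it is the normal fan of a polyhedron. This means that there are real numbers $\varphi_i$ such that, for $\sigma\subset I$,
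$$\sigma\in\Sigma\iff \exists\, w\in M_{\mathbb R}:\ \langle a_i,w\rangle\le\varphi_i\text{ for all }i,\text{ with equality for }i\in\sigma. \tag{1}$$
It is *convex* if, in addition, each $\sigma\in\Sigma$ admits a $w$ with $\langle a_i,w\rangle\le1$ for all $i$ and equality on $\sigma$. This is the hypothesis of [HL].

Let $\Sigma'$ be a semiprojective stacky fan in $M$, with vectors $b_j$ and numbers $\varphi_j$ indexed by a set $J$ disjoint from $I$. The fans are *dual* if $p_{ij}:=\langle a_i,b_j\rangle\ge0$ for all $i,j$.

Put $U_\Sigma=\{z\in\mathbb C^I:\{i:z_i=0\}\in\Sigma\}$ and $\hat X=U_\Sigma\times T_{\mathbb C}$. The toric stack of $\Sigma$ is
$$X=[\hat X/(\mathbb C^*)^I],\qquad t\cdot(z,x)=\Big(tz,\ x\prod_i a_i(t_i)^{-1}\Big),$$
with toric divisors $D_i=\{z_i=0\}$. For $\lambda\gg0$ and arbitrary phases $\gamma_j\in\mathbb R$, set
$$c_j=\exp(-\lambda\varphi_j)\,e(\gamma_j),\qquad m_j=c_j\,x^{b_j}\prod_i z_i^{p_{ij}},\qquad W=\sum_j m_j,\qquad \rho=\sum_j|m_j|.$$
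With $G=(S^1)^I$, define
$$K^*(X,W)=K_G^*(\hat X,F),\qquad F=\{\rho<2,\ \operatorname{Re}W>1\}.$$
This is the orbifold K-theory of $X$ relative to a thickened Milnor fibre. It is ordinary relative K-theory if $X$ is a manifold. Exchanging the fans defines $X',W',D'_j$ and $G'=(S^1)^J$, with phases $\gamma_i$.

**Theorem A.** *Let $\Sigma,\Sigma'$ be semiprojective dual stacky fans and let $\lambda$ be large. The groups $K^*(X,W)$ and $K^*(X',W')$ form local systems over the tori of phases. Let $\operatorname{Mon}_j$ and $\operatorname{Mon}_i$ be the monodromies obtained by increasing $\gamma_j$ and $\gamma_i$ by $1$. There is an isomorphism*
$$\Phi:K^k(X,W)\xrightarrow{\ \sim\ }K^{k+d}(X',W'),\qquad k\in\mathbb Z/2,$$
*such that, for all $i\in I$ and $j\in J$,*
$$\Phi(\operatorname{Mon}_j\alpha)=\mathcal O(D'_j)\otimes\Phi(\alpha),\qquad \Phi(\mathcal O(D_i)\otimes\alpha)=\operatorname{Mon}_i\Phi(\alpha). \tag{2}$$
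*If $\Sigma'$ is convex, then $K^*(X,W)=K^*(X,\{\operatorname{Re}W>R\})$ for every $R\ge1$.*

Without convexity the cutoff $\rho<2$ is necessary. The Hirzebruch surface $\mathbb F_3$ has K-theory of rank 4, while its mirror potential has 5 critical points on the whole torus.

### 1.3 Consequences

**Corollary B.** *Let $Z,Z'$ be a Batyrev–Borisov mirror pair of dimension $n$, realized as smooth substacks of projective simplicial crepant toric partial resolutions $\mathbf P,\mathbf P'$.*

1. *We have $K^k(Z)\cong K^{k+n}(Z')$. Near the large complex structure limits, one isomorphism identifies the monodromy of each coefficient on either side with tensoring by the corresponding line bundle on the other.*
2. *If $Z,Z'$ are smooth threefolds with $b_1=0$, then*
$$|H_1(Z,\mathbb Z)|\cdot|\operatorname{Tors}H^3(Z,\mathbb Z)|=|H_1(Z',\mathbb Z)|\cdot|\operatorname{Tors}H^3(Z',\mathbb Z)|.$$
3. *Let $Z^\circ$ be the part of $Z$ in the dense torus, and let $Z'_0\subset\mathbf P'$ be the large complex structure limit of $Z'$. If $\mathbf P'$ is a manifold, then $K_k(Z^\circ)\cong K^{k+n}(Z_0')$.*

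Part 3 is the limiting form of the conjecture in [Tr, §3].

**Corollary C.** *Let $Z$ be a smooth $n$-dimensional complete intersection of globally generated divisors in a projective toric orbifold. Let $(X',W')$ be its Landau–Ginzburg mirror, recalled in §7. Then $K^k(Z)\cong K^{k+n}(X',W')$, and tensoring by $K_Z^{-1}$ corresponds to the monodromy of the loop $e(t)W'$, $0\le t\le1$.*

No positivity is assumed for $-K_Z$.

**Corollary D.** *Let $(p_{ij})$ be a nonsingular $d\times d$ matrix of nonnegative integers. Let $f=\sum_j\prod_i z_i^{p_{ij}}$ and let $f'$ be its transpose. Let $\Gamma$ be any group of diagonal symmetries of $f$, with dual group $\Gamma'$. Then*
$$K^k_\Gamma(\mathbb C^d,f^{-1}(1))\cong K^{k+d}_{\Gamma'}(\mathbb C^d,f'^{-1}(1)).$$

The singularities need not be isolated.

**Corollary E.** *For convex dual fans and Zariski-general coefficients,*
$$K^k(X,\{\operatorname{Re}W\gg0\})\cong K^{k+d}(X',\{\operatorname{Re}W'\gg0\}).$$
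*These groups depend only on the vectors $a_i$ and $b_j$.*

This answers both of Clarke's questions for integral K-theory. I do not prove that $\Phi$ preserves Euler forms or Hodge filtrations.

### 1.4 Method

We replace the two models by degenerate dual torus fibrations over one cubical complex. This step is inspired by tropical localization [Mi] and by the skeleta of [FLTZ, RSTZ]. The complex of orthogonal pairs of cones also underlies [HL].

Treumann [Tr, §3] proposes a Fourier transform along dual torus fibres, and identifies the main obstacle as extending the Poincaré bundle over the singular fibres. In our models the bundle extends, in the manner of Deligne's canonical extension, off an explicit locus of real codimension three. The support condition imposed by $W$ avoids one half of this locus. We integrate over 2-spheres linking the other half.

## 2. Standard tools

We write $K_G$ for representable equivariant K-theory and $K_{G,c}$ for the compactly supported theory [Se]. The latter has proper pullbacks, extension by zero from open sets, and Mayer–Vietoris sequences for closed covers. It vanishes on any product $S\times(0,1]$. We use three further facts.

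**(T1) Covers.** Suppose a $G$-map respects two finite invariant covers with the same index set, each consisting either of open sets or of compact semialgebraic sets. If it induces isomorphisms on $K_G$ of all members and all their intersections, then it does so on the unions. This follows from Mayer–Vietoris by induction.

**(T2) Moment-angle complexes.** Let $\mathbb D$ be the closed unit disc. For any simplicial complex $\Sigma$ with vertices in $I$, the set $\mathcal Z_\Sigma=\{z\in\mathbb D^I:\{i:|z_i|<1\}\in\Sigma\}$ is a $G$-deformation retract of $U_\Sigma$ [BP, Theorem 4.7.5].

**(T3) Integration over an orbifold.** The group $G$ acts on $\mathcal X=U_\Sigma\times T$ with finite stabilizers. The orbifold $[\mathcal X/G]$ has dimension $|I|+d$. It is K-oriented, since its tangent bundle plus $\operatorname{Lie}G$ is $\mathbb C^I\oplus N_{\mathbb R}$. Its Dirac operator defines a K-homology class of $C_0(\mathcal X)\rtimes G$; see [Fa, Ka], and [HR, Ch. 10] for open manifolds. For a locally compact $G'$-space $S$, Kasparov product with this class gives
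$$\int:K^k_{G\times G',c}(\mathcal X\times S)\to K^{k-|I|-d}_{G',c}(S).$$
As a product with a fixed class, this map is $R(G')$-linear and commutes with proper pullbacks in $S$ and, up to sign, with boundary maps. On an open subset $G\times_\Gamma V\subset\mathcal X$ with $\Gamma$ finite, it is the usual equivariant Gysin map of $V\times S\to S$, followed by taking $\Gamma$-invariants.

## 3. A compact model

Define
$$\Lambda=\{\sigma\sqcup\tau:\ \sigma\in\Sigma,\ \tau\in\Sigma',\ p_{ij}=0\text{ for all }i\in\sigma,\ j\in\tau\},$$
$$B=\{(u,v)\in[0,1]^I\times[0,1]^J:\ \{i:u_i<1\}\sqcup\{j:v_j<1\}\in\Lambda\}.$$
For $(z,x)\in\mathbb C^I\times T$ and $(z',x')\in\mathbb C^J\times T'$, put
$$\mu_j=e(\gamma_j+\langle x,b_j\rangle)\prod_i z_i^{p_{ij}},\qquad \mu'_i=e(\gamma_i+\langle a_i,x'\rangle)\prod_j (z'_j)^{p_{ij}}.$$
The models are
$$\bar Y=\{(z,x,v):(|z|,v)\in B,\ x\in T\},\qquad Y=\{\mu_j\ne1\text{ whenever }v_j=0\}\subset\bar Y,$$
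$$\bar Y'=\{(u,z',x'):(u,|z'|)\in B,\ x'\in T'\},\qquad Y'=\{\mu'_i\ne1\text{ whenever }u_i=0\}\subset\bar Y'.$$
The barred spaces are compact, and $Y,Y'$ are open in them.

**Proposition 3.1.** *For large $\lambda$ there is an $R(G)$-linear isomorphism $K^*(X,W)\cong K^*_{G,c}(Y)$. Likewise $K^*(X',W')\cong K^*_{G',c}(Y')$.*

Put $\kappa=1/(|J|+1)$. Call a point of $\hat X$ *admissible* if $\kappa\le\rho\le2$. If $\Sigma'$ is convex, we drop the upper bound.

**Lemma 3.2.** *Fix $\varepsilon>0$. For large $\lambda$, the set $\tau=\{j:|m_j|>\varepsilon\rho\}$ belongs to $\Sigma'$ at every admissible point.*

*Proof.* After slightly relaxing the bounds on $\rho$, continuity lets us assume that all $z_i\neq0$. Then $\log|m_j|=\lambda(\langle n,b_j\rangle-\varphi_j)$ for some $n\in N_{\mathbb R}$. Put $s=0$, or $s=\lambda^{-1}\log\max(1,\rho)$ in the convex case. Up to a uniform error $O(1/\lambda)$, the pair $(n,s)$ solves
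$$\langle n,b_j\rangle\le\varphi_j+s\ \ (j\in J),\qquad \langle n,b_j\rangle=\varphi_j+s\ \ (j\in\tau),\qquad s=0\ \ (\text{resp. }s\ge0).$$
By Farkas' lemma, an insoluble system of this kind stays insoluble under small changes of its constants. There are finitely many $\tau$, so for large $\lambda$ there is an exact solution $(n,s)$. If $s=0$, then $\tau\in\Sigma'$ by (1).

In the convex case, write $\sum_{j\in\tau}b_j=\sum_{k\in\eta}\beta_kb_k$ with $\eta\in\Sigma'$ and $\beta_k\ge0$. This is possible because a normal fan has convex support. Convexity of $\Sigma'$ gives $\sum\beta_k\le|\tau|$. Pairing with $n$ therefore gives $\sum_\tau\varphi_j\le\sum_\eta\beta_k\varphi_k$.

Let $w\in N_{\mathbb R}$ satisfy (1) for $\eta$. The last sum equals $\sum_\tau\langle w,b_j\rangle$. Hence $\langle w,b_j\rangle=\varphi_j$ for all $j\in\tau$, and $\tau\in\Sigma'$. ∎

Let $V_j=\{\rho<2,\ \operatorname{Re}m_j>\kappa\}$ and $A=\bigcup_jV_j$. Then $F\subset A$.

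**Lemma 3.3.** *Let $\lambda$ be large.*

(a) *The inclusion $F\subset A$ is a $G$-homotopy equivalence.*

(b) *If $\Sigma'$ is convex, so are the inclusions $F\subset\{\operatorname{Re}W>1\}\supset\{\operatorname{Re}W>R\}$ for $R\ge1$. In that case $W$ has no critical point with $\rho\ge\kappa$.*

*Proof.* A vector $\zeta\in N_{\mathbb C}$ acts on the factor $T_{\mathbb C}$, with $\zeta m_j=\langle\zeta,b_j\rangle m_j$. Fix an admissible point and complex numbers $w_j$ with $|w_j|\le2$. The $b_j$ indexed by the set $\tau$ of Lemma 3.2 are independent. So we can solve $\langle\zeta,b_j\rangle=w_j$ for $j\in\tau$, with $|\zeta|$ bounded in terms of $\Sigma'$ alone. If $\varepsilon$ is small enough, then
$$\sum_{j\in J}|m_j|\,|\langle\zeta,b_j\rangle-w_j|\le\delta\rho,\qquad\delta=\kappa/100.$$
Take $w_j=\bar m_j/|m_j|-4/5$, with $w_j=0$ if $m_j=0$. This gives
$$\zeta(\operatorname{Re}m_j)\ge\tfrac15|m_j|-\delta\rho,\qquad \zeta(\operatorname{Re}W)>\tfrac1{10}\rho,\qquad \zeta\rho\le\operatorname{Re}W-\tfrac45\rho+\delta\rho. \tag{3}$$
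The choice $w_j=-1$ gives $\zeta\rho<-\rho/2$ instead.

Each requirement below is a strict linear inequality in $\zeta$, imposed on a closed invariant set. An invariant partition of unity therefore patches pointwise choices into a bounded smooth invariant function $\zeta$. Its flow is complete and equivariant.

(a) On $\{\kappa\le\rho\le2,\ \operatorname{Re}W\le3/2\}$, the estimates (3) let us require:

* $\zeta(\operatorname{Re}W)>\kappa/10$ everywhere;
* $\zeta(\operatorname{Re}m_j)>0$ where $\operatorname{Re}m_j\ge\kappa$;
* $\zeta\rho<0$ where $\rho=2$.

Multiply $\zeta$ by a cutoff equal to $1$ for $\operatorname{Re}W\le5/4$ and to $0$ for $\operatorname{Re}W\ge3/2$. The forward flow preserves $F$ and each $V_j$. It carries $A$ into $F$ in time $40/\kappa$.

(b) On $\{\rho\ge3/2,\ \operatorname{Re}W\ge1\}$, require $\zeta\rho<-\rho/10$ everywhere and $\zeta(\operatorname{Re}W)>0$ where $\operatorname{Re}W=1$. Use (3) where $\operatorname{Re}W=1$, and $w_j=-1$ elsewhere. Multiply by a cutoff equal to $0$ for $\rho\le3/2$ and to $1$ for $\rho\ge7/4$. The forward flow preserves $F$ and $\{\operatorname{Re}W>1\}$. It carries each point of the latter into $F$ in time $10\log\rho$.

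The middle inequality of (3) excludes critical points. It also gives a flow carrying $\{\operatorname{Re}W>1\}$ into $\{\operatorname{Re}W>R\}$ and preserving both. ∎

*Proof of Proposition 3.1.* Put
$$B'=\{v\in[0,1]^J:\{j:v_j<1\}\in\Sigma'\},\qquad B'_j=\{v\in B':v_j<1\},$$
$$H_j=\{\operatorname{Re}m_j>0\}\subset\hat X,\qquad S_j=\{v_j=0,\ \mu_j=1\}\subset\bar Y.$$
A subscript $\tau\subset J$ denotes the intersection over $j\in\tau$. Consider the maps of pairs
$$(\hat X,A)\leftarrow\Big(\hat X\times B',\bigcup_j V_j\times B'_j\Big)\to\Big(\hat X\times B',\bigcup_j H_j\times B'_j\Big)\leftarrow\Big(\bar Y,\bigcup_j S_j\Big).$$
The first pair computes $K^*(X,W)$ by Lemma 3.3, and the last computes $K^*_{G,c}(Y)$. On the ambient spaces all three maps are equivalences: retract to $v=(1,\dots,1)$ and use (T2).

By (T1), it remains to compare the intersections indexed by each nonempty $\tau$. If $\tau\notin\Sigma'$, they are all empty, using Lemma 3.2 for $V_\tau$. So let $\tau\in\Sigma'$, and choose $n_j\in N_{\mathbb R}$, $j\in\tau$, dual to the $b_j$, $j\in\tau$.

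*First map.* The set $B'_\tau$ is star-shaped about the point with coordinates $0$ on $\tau$ and $1$ elsewhere.

*Second map.* We show that $V_\tau\subset H_\tau$ is an equivalence. Rotating $x$ in the directions $n_j$ shrinks $\arg m_j$ to $0$ for $j\in\tau$. This retracts the two sets onto the subsets $V_\tau^+\subset H_\tau^+$ where these $m_j$ are positive.

For $\omega\in H_\tau^+$, the set $\{n\in N_{\mathbb R}:\exp(n)\omega\in V_\tau^+\}$ is convex and is defined by strict inequalities. To see that it is nonempty, replace the zero coordinates $z_i$ of $\omega$ by $1$. This leaves $m_j$ unchanged for $j\in\tau$ and decreases no $|m_k|$. Since $\Sigma'$ is simplicial, some $w\in N_{\mathbb R}$ satisfies (1) with equality exactly on $\tau$. We can then arrange
$$\log|m_k|=\lambda(\langle w,b_k\rangle-\varphi_k)+\log(3\kappa/2)\sum_{j\in\tau}\langle n_j,b_k\rangle\qquad(k\in J).$$
Now $m_j=3\kappa/2$ on $\tau$, and the other monomials tend to $0$ as $\lambda\to\infty$. So the point lies in $V_\tau^+$.

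A partition of unity gives a continuous invariant choice $n(\omega)$. The homotopy $\exp(t\,n(\omega))\omega$ preserves $H_\tau^+$, preserves $V_\tau^+$ by convexity, and ends in $V_\tau^+$.

*Third map.* Let $I_\tau=\{i:p_{ij}=0\text{ for all }j\in\tau\}$, and let $\Sigma_\tau$ be the restriction of $\Sigma$ to $I_\tau$. On $H_\tau$ we have $z_i\ne0$ for $i\notin I_\tau$. In the coordinate $y=x\prod_{i\notin I_\tau}a_i(z_i)$,
$$H_\tau=U_{\Sigma_\tau}\times\{y\in T_{\mathbb C}:\operatorname{Re}(c_jy^{b_j})>0,\ j\in\tau\}.$$
Moving $v_k$ to $1$ for $k\notin\tau$ retracts $S_\tau$ onto
$$\mathcal Z_{\Sigma_\tau}\times\{y\in T:c_jy^{b_j}>0,\ j\in\tau\}.$$
Each factor here is an equivariant deformation retract of the corresponding factor of $H_\tau$. ∎

All bounds in this section are uniform in the phases. The proofs apply unchanged to the total families over a segment of phases, compatibly with restriction to fibres.

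## 4. Extending the Poincaré bundle

Let $\mathcal P$ be the line bundle on $T\times T'$ obtained from $N_{\mathbb R}\times M_{\mathbb R}\times\mathbb C$ by the identifications
$$[\xi,\xi',w]=[\xi+n,\ \xi'+m,\ e(\langle n,\xi'\rangle)w],\qquad n\in N,\ m\in M.$$
Let $\Omega\subset\mathbb C^I\times T\times\mathbb C^J\times T'$ be the open set on which, for all $i,j$,
$$z_i=0\ \Rightarrow\ \mu'_i\notin\mathbb R_{\le0},\qquad z'_j=0\ \Rightarrow\ \mu_j\notin\mathbb R_{\ge0}.$$
Let $\Omega^\circ$ be the dense subset where no $z_i$ or $z'_j$ vanishes. There, write $z_i=|z_i|e(\theta_i)$ and $z'_j=|z'_j|e(\theta'_j)$. Pull back $\mathcal P$ by the $G\times G'$-invariant map
$$\Big(x+\sum_i\theta_ia_i,\ \ x'+\sum_j\theta'_jb_j\Big):\Omega^\circ\to T\times T'.$$
We extend this bundle to $\Omega$ by specifying local frames.

Take a point of $\Omega$ with zero sets $\sigma=\{i:z_i=0\}$ and $\tau=\{j:z'_j=0\}$. Since $\mu_j\ne0$ for $j\in\tau$, we have
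$$\langle a_i,b_j\rangle=0\qquad(i\in\sigma,\ j\in\tau). \tag{4}$$
Near the point, choose continuous lifts $y\in N_{\mathbb R}$ of $x+\sum_{i\notin\sigma}\theta_ia_i$ and $y'\in M_{\mathbb R}$ of $x'+\sum_{j\notin\tau}\theta'_jb_j$. For $i\in\sigma$ and $j\in\tau$, the phases of $\mu'_i$ and $\mu_j$ are $e(\gamma_i+\langle a_i,y'\rangle)\ne-1$ and $e(\gamma_j+\langle y,b_j\rangle)\neq1$. Hence the integers
$$k_i=\big\lfloor\gamma_i+\langle a_i,y'\rangle+\tfrac12\big\rfloor,\qquad l_j=\big\lfloor\gamma_j+\langle y,b_j\rangle\big\rfloor$$
are locally constant. On the nearby part of $\Omega^\circ$, define
$$\mathbf s=\Big[\,y+\sum_\sigma\theta_ia_i,\ \ y'+\sum_\tau\theta'_jb_j,\ \ e\Big(\sum_\sigma\theta_i(\langle a_i,y'\rangle-k_i)+\sum_\tau\theta'_jl_j\Big)\Big]. \tag{5}$$

**Lemma 4.1.** *The sections (5) are local frames of a $G\times G'$-equivariant line bundle $L$ on $\Omega$. Increasing $\gamma_j$ by $1$ replaces $L$ by $L\otimes\mathcal O(-D'_j)$. Increasing $\gamma_i$ by $1$ replaces $L$ by $L\otimes\mathcal O(D_i)$.*

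*Proof.* By (4) and the definition of $\mathcal P$, the section $\mathbf s$ is unchanged when an integer is added to $\theta_i$ for $i\in\sigma$, or to $\theta'_j$ for $j\in\tau$. So it is single-valued. We check that the ratio of any two frames extends to a continuous nowhere-zero function.

* Replacing $y'$ by $y'+m$ does not change $\mathbf s$.
* Replacing $y$ by $y+n$ adds $\langle n,b_j\rangle$ to $l_j$ and multiplies $\mathbf s$ by $e(-\langle n,y'\rangle)$.
* At a nearby point with zero sets $\sigma_1\subset\sigma$ and $\tau_1\subset\tau$, use the lifts $y+\sum_{\sigma\setminus\sigma_1}\theta_ia_i$ and $y'+\sum_{\tau\setminus\tau_1}\theta'_jb_j$. By (4), the relevant pairings and integers are unchanged. The ratio of the frames is
$$e\Big(\sum_{\sigma\setminus\sigma_1}\theta_i(\langle a_i,y'\rangle-k_i)+\sum_{\tau\setminus\tau_1}\theta'_jl_j\Big),$$
which is continuous near that point.

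A small element $(g,g')\in\mathbb R^I\times\mathbb R^J$ changes $\mathbf s$ by the continuous factor $e\big(\sum_\sigma g_i(\langle a_i,y'\rangle-k_i)+\sum_\tau g'_jl_j\big)$. So the action of the connected group $G\times G'$ extends over $\Omega$.

Increasing $\gamma_j$ by $1$ multiplies the frames along $z'_j=0$ by $z'_j/|z'_j|$. Increasing $\gamma_i$ by $1$ multiplies the frames along $z_i=0$ by $(z_i/|z_i|)^{-1}$. These are the stated twists. ∎

## 5. The Fourier transform

On $\mathbb C^I\times T\times\bar Y'$ define invariant functions
$$h_i=|z_i|^2+(1-u_i)\,|1+\mu'_i|^2\qquad(i\in I).$$
Let $\bar C$ be the compact set where $h\in[1,2]^I$. On $\bar C$,
$$|z_i|<1\ \Rightarrow\ u_i<1. \tag{6}$$
Put $r(z)_i=z_i/\max(1,|z_i|)$. By (6) there is a map
$$\pi:\bar C\to\bar Y\times[1,2]^I,\qquad (z,x;u,z',x')\mapsto\big((r(z),x,|z'|),\,h\big).$$
Let $C=\pi^{-1}(Y\times(1,2)^I)$. Then $\pi:C\to Y\times(1,2)^I$ is proper.

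**Lemma 5.1.** *The set $C$ is an open subset of $\mathcal X\times Y'$. Forgetting $u$ maps $C$ into $\Omega$.*

*Proof.* The set $C$ is open in $\mathbb C^I\times T\times\bar Y'$, and (6) gives $z\in U_\Sigma$. If $u_i=0$, then $|1+\mu'_i|^2<2$, so $\mu'_i\ne1$. This proves the first claim.

Suppose $z_i=0$. Then $u_i<1$, so $|z'_j|=1$ whenever $p_{ij}>0$. Thus $|\mu'_i|=1$, and $h_i>1$ gives $\mu'_i\neq-1$.

Suppose $z'_j=0$. Whenever $p_{ij}>0$ we have $u_i=1$, hence $|z_i|>1$. So $\mu_j(z,x)$ is nonzero, with phase $\mu_j(r(z),x)$. This phase is not $1$, by the definition of $Y$. ∎

Define $\Phi$ as the composite
$$K^k_{G,c}(Y)\cong K^{k+|I|}_{G,c}(Y\times(1,2)^I)\xrightarrow{L\otimes\pi^*}K^{k+|I|}_{G\times G',c}(C)\to K^{k+|I|}_{G\times G',c}(\mathcal X\times Y')\xrightarrow{\int}K^{k-d}_{G',c}(Y'),$$
where the unlabelled arrow is extension by zero.

**Theorem 5.2.** *The map $\Phi$ is an isomorphism.*

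*Proof.* **Step 1: reduction to a simplex.** Replacing $\Lambda$ by a subcomplex $\Lambda_1$ defines closed subsets $Y(\Lambda_1)$ and $Y'(\Lambda_1)$. Let $C(\Lambda_1)$ be the part of $C$ over $Y'(\Lambda_1)$. These three constructions preserve unions and intersections. By (6), $\pi$ maps $C(\Lambda_1)$ into $Y(\Lambda_1)\times(1,2)^I$.

So $\Phi$ is defined for every subcomplex, and each of its four steps respects Mayer–Vietoris sequences up to sign. A complex that is not a simplex is a union of two proper subcomplexes. By induction and the five lemma, we may assume that $\Lambda_1$ consists of all faces of one simplex $\sigma\sqcup\tau\in\Lambda$, possibly the empty one.

**Step 2: splitting.** On $C(\Lambda_1)$ we have $1<|z_i|^2=h_i<2$ for $i\notin\sigma$, and $|z'_j|=1$ for $j\notin\tau$. Replace $x$ by $x+\sum_{i\notin\sigma}\theta_ia_i$ and $x'$ by $x'+\sum_{j\notin\tau}\theta'_jb_j$. Each circle indexed outside $\sigma\sqcup\tau$ then acts only on its own coordinate, and acts freely. Divide these circles out. For $i\notin\sigma$, integration over the remaining interval cancels the corresponding suspension in $\Phi$.

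We may thus assume that $I=\sigma$, $J=\tau$, all $p_{ij}$ vanish, and $B$ is a cube. Choose a splitting
$$N=N_a\oplus N_0\oplus N_b,$$
where $N_a$ is the saturation of the span of the $a_i$, and $N_a\oplus N_0$ is the annihilator of the $b_j$. Split $M$ dually. The spaces $Y,Y',C$, the frames (5) and the integration all decompose into three factors.

We treat the factors separately. Their K-groups will be seen to be free, so the Künneth theorem completes the proof.

**Step 3: $I=J=\varnothing$.** Here $\Phi(\alpha)=\int_T\mathcal P\otimes\alpha$ is the classical transform. It is a product of transforms of rank one. In rank one, $[\mathcal P]=1\pm\beta\beta'$, where $\beta,\beta'$ generate $K^1$ of the two circles. So $\Phi(1)=\pm\beta'$ and $\Phi(\beta)=\pm1$.

**Step 4: $I=\varnothing$ and the $b_j$ form a basis of $M_{\mathbb Q}$.** Here $Y'=\mathbb D^J\times T'$ retracts onto $\{0\}\times T'=G'/\Gamma'$. The group $\Gamma'$ is finite, with character group $\mathbb Z^J/N$. So the target of $\Phi$ is $R(\Gamma')$.

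Restriction from $Y$ to $Y_0=Y\cap\{v=0\}$ is an isomorphism on compactly supported K-theory. Indeed, stratify the complement by the zero set of $v$; every stratum has a factor $(0,1]$. The set $Y_0$ is the disjoint union of the open cells
$$l_j<\gamma_j+\langle y,b_j\rangle<l_j+1\quad(j\in J),$$
indexed by $l\in\mathbb Z^J/N$.

Over $z'=0$ we have $C=Y_0\times T'$. On the part over the cell $l$, formula (5) trivializes $L$ and identifies it with $\mathcal O(-\sum l_jD'_j)$. So $\Phi$ sends the Bott generator of this cell to plus or minus the character $-l$ of $\Gamma'$. It therefore carries a basis to a basis.

**Step 5: $J=\varnothing$ and the $a_i$ form a basis of $N_{\mathbb Q}$.** Now $[\mathcal X/G]=[\mathbb C^I/\Gamma]$, where $\Gamma$ is finite with character group $\mathbb Z^I/M$. The source of $\Phi$ is $R(\Gamma)$. As in Step 4, the target is freely generated by the Bott classes of the cells of $Y'\cap\{u=0\}$. These cells are
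$$\gamma_i+\langle a_i,y'\rangle=q_i+\tfrac12+s_i,\qquad |s_i|<\tfrac12\quad(i\in I),$$
indexed by $q\in\mathbb Z^I/M$.

On such a cell, $\mu'_i=-e(s_i)$ and $h_i=|z_i|^2+t_i^2$, where $t_i=2\sin\pi s_i$. The part of $C$ over the cell is therefore a product of spherical shells in copies of $\mathbb C\times\mathbb R$. The suspension classes pull back to the Thom classes of the spheres $S_i^2=\{h_i=3/2\}$.

Where all $z_i\ne0$, the bundle $L$ has the invariant trivialization $[\xi,y',e(\langle\xi,y'\rangle)]$. Relative to it, the frame (5) is a continuous unit times $\prod_{i\in\sigma}e(-k_i\theta_i)$. Here $k_i=q_i$ at the pole $t_i<0$, and $k_i=q_i+1$ at the pole $t_i>0$. Thus
$$L\cong\chi_q\otimes\boxtimes_iL_i,$$
where $\chi_q$ is the character $\mathcal O(\sum q_iD_i)$, and $L_i$ is an equivariant line bundle of degree $\pm1$ on $S_i^2$ that does not depend on $q$.

The K-orientation of $S_i^2\subset\mathbb C\times\mathbb R$ has determinant of degree zero. Its Dirac operator twisted by $L_i$ is therefore the Dolbeault operator of a line bundle of degree $0$ or $-2$. In either case the equivariant index is plus or minus a single character.

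By (T3) and transitivity of Gysin maps, the coefficient of $\Phi(\chi)$ on the cell $q$, for a character $\chi$ of $\Gamma$, is
$$\pm\dim(\chi\otimes\chi_q\otimes\chi_*)^\Gamma,$$
where $\chi_*$ is a fixed character. The $\chi_q$ run exactly once through the characters of $\Gamma$. So $\Phi$ is given by a signed permutation matrix. ∎

## 6. Proof of Theorem A

Proposition 3.1 and Theorem 5.2 give the isomorphism. Lemma 3.3(b) gives the last assertion. It remains to treat monodromy.

Let $Q\subset\mathbb R^{I\sqcup J}$ be a segment of phases, and let $Y_Q$ be the total family. Restriction $K^*_{G,c}(Y_Q)\to K^*_{G,c}(Y_\gamma)$ is an isomorphism for every $\gamma\in Q$. Indeed, Mayer–Vietoris reduces this to a simplex $\sigma\sqcup\tau$. There the family is trivialized by translating $x$, since the $b_j$ with $j\in\tau$ are independent.

By §3, the same holds for the family of pairs $(\hat X,F)$. These restriction isomorphisms define the local system $K^*(X,W)$. The same argument applies to $X'$.

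The integers $k_i,l_j$ are locally constant in the phases as well as in the point. So $L$ and $\Phi$ are defined over $Q$, compatibly with restriction. Hence $\Phi_\gamma$ is a morphism of local systems on $\mathbb R^{I\sqcup J}$.

The space $Y'$ does not depend on $\gamma_j$, and $Y$ does not depend on $\gamma_i$. Writing $\mathbf 1_i,\mathbf 1_j$ for the coordinate vectors, we get
$$\Phi_{\gamma+\mathbf 1_j}\circ\operatorname{Mon}_j=\Phi_\gamma,\qquad \Phi_{\gamma+\mathbf 1_i}=\operatorname{Mon}_i\circ\,\Phi_\gamma.$$
Lemma 4.1 gives
$$\Phi_{\gamma+\mathbf 1_j}(\alpha)=\mathcal O(-D'_j)\otimes\Phi_\gamma(\alpha),\qquad \Phi_{\gamma+\mathbf 1_i}(\alpha)=\Phi_\gamma(\mathcal O(D_i)\otimes\alpha).$$
Together these are the identities (2). ∎

## 7. Proofs of the corollaries

**Corollary C.** Let $\mathbf P$ be the ambient orbifold, with ray vectors $\nu$. Let $E_\ell=\sum_\nu k_{\ell\nu}D_\nu$, $1\le\ell\le r$, be the divisors, and let $\Delta_\ell$ be their polytopes. Let $\Sigma$ be the fan of
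$$X=\operatorname{Tot}\Big(\bigoplus_\ell\mathcal O(-E_\ell)\Big).$$
Its vectors are $(\nu,k_{1\nu},\dots,k_{r\nu})$ and $(0,\mathbf e_\ell)$ [Cl, §2]. It is semiprojective: take the $\varphi_\nu$ from an ample divisor and $\varphi=0$ on the last $r$ vectors, and use that an ample divisor plus a nef divisor is ample. It is convex if $-K_{\mathbf P}-\sum E_\ell$ is nef.

Let $\Sigma'$ be the fan over a regular lattice triangulation of $\operatorname{conv}\bigcup_\ell(\Delta_\ell\times\{\mathbf e_\ell\})$. It is convex and dual to $\Sigma$, and $(X',W')$ is the mirror in the statement. We have $W=\sum p_\ell f_\ell$, where the $p_\ell$ are fibre coordinates and $f_\ell$ is a section of $\mathcal O(E_\ell)$.

The $f_\ell$ vanish transversally. Otherwise $W$ would be critical along a line in some fibre of $X\to\mathbf P$. The vertex monomials generate each $\mathcal O(E_\ell)$, so $\rho$ is unbounded on that line. This contradicts Lemma 3.3(b). By Ehresmann's theorem all transverse complete intersections of these divisors are diffeomorphic as orbifolds, so we may take $Z=\{f_1=\dots=f_r=0\}$.

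The projection $(X,\{\operatorname{Re}W>1\})\to(\mathbf P,\mathbf P\setminus Z)$ has vector spaces and half-spaces as fibres, so it is an equivalence of pairs. The Thom isomorphism gives
$$K^*(X,W)\cong K^*(\mathbf P,\mathbf P\setminus Z)\cong K^*(Z), \tag{7}$$
compatibly with line bundles and with families. Finally, $d=n+2r$ and $\mathcal O(\sum_iD_i)|_Z=K_Z^{-1}$. Apply Theorem A. ∎

**Corollary B.** (1) Let $(\Delta_\ell)$ and $(\nabla_\ell)$ be dual nef partitions [Bo]. Then $E_\ell=\sum_{\nu\in\nabla_\ell}D_\nu$ has polytope $\Delta_\ell$, and $\sum E_\ell=-K_{\mathbf P}$. The symmetric statements hold for divisors $E'_\ell$ on $\mathbf P'$.

Take for $\Sigma$ and $\Sigma'$ the fans of the two total spaces. Both are convex. The vectors of $\Sigma'$ are the $(m,\mathbf e_\ell)$, where $m\in\Delta_\ell$ is zero or a ray vector of $\mathbf P'$. These $m$ include all vertices of $\Delta_\ell$. So the fans are dual, and (7) applies on both sides. Theorem A gives the claim.

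(2) The Atiyah–Hirzebruch spectral sequence of a closed oriented 6-manifold degenerates [Tr, §2]. This gives an exact sequence
$$0\to H^5(Z,\mathbb Z)\to K^1(Z)\to H^3(Z,\mathbb Z)\to0,$$
in which $H^5\cong H_1$ is finite. The product in the statement is therefore $|\operatorname{Tors}K^1(Z)|$. Part 1 gives $\operatorname{Tors}K^1(Z)\cong\operatorname{Tors}K^0(Z')$. Poincaré duality and universal coefficients give $\operatorname{Tors}K^0(Z')\cong\operatorname{Tors}K^1(Z')$.

(3) Keep $\Sigma'$, and replace $\Sigma$ by the cone on the vectors $(0,\mathbf e_\ell)$ with its faces. The argument for (7) gives
$$K^*(X,W)\cong K^*(Z^\circ),\qquad K^*(X',W')\cong K^*(\mathbf P',\mathbf P'\setminus Z'_0),$$
where $Z'_0=\bigcap_\ell E'_\ell$. Theorem A and Alexander duality give $K^k(Z^\circ)\cong K_{k+n}(Z'_0)$. All these groups are finitely generated, so universal coefficients give the stated form. ∎

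**Corollary D.** A Berglund–Hübsch–Krawitz pair comes from two simplicial cones of full dimension [Cl, §3]. Their fans are convex, with $X=[\mathbb C^d/\Gamma]$ and $X'=[\mathbb C^d/\Gamma']$. Since $(p_{ij})$ is nonsingular, rescaling the coordinates makes all coefficients equal to $1$. For the same reason there is a diagonal action of $\mathbb C$ under which $t$ multiplies $f$ by $\exp(t)$. So $\{\operatorname{Re}f>1\}$ is equivariantly the product of a half-plane with $f^{-1}(1)$. The same holds for $f'$. Apply Theorem A. ∎

**Corollary E.** Let $O$ be a torus orbit in the coarse space of $X$. By Verdier's theorem [Ve, Corollaire 5.1], the map
$$O\times\mathbb C^J\to\mathbb C\times\mathbb C^J,\qquad(x,c)\mapsto(W_c(x),c),$$
is a topological fibre bundle off a hypersurface $\{g(t,c)=0\}$. Choose one $g$ that works for all orbits. Let $\mathcal U\subset\mathbb C^J$ be the connected Zariski-open set where the leading coefficient of $g$ in $t$ is nonzero.

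Over a compact arc in $\mathcal U$, and for $R\gg0$, the family $\{\operatorname{Re}W_c>R\}\cap O$ is trivial and its homotopy type does not change as $R$ increases. The preimage of $O$ in $\hat X$ is equivariantly the product of $O$ with a torus. Filtering by orbits and using Thom isomorphisms and the five lemma, we find that $K^*(X,\{\operatorname{Re}W_c\gg0\})$ is independent of $c\in\mathcal U$ up to isomorphism.

The real torus $\{|c_j|=\exp(-\lambda\varphi_j)\}$ is Zariski dense, so it meets $\mathcal U$. The same holds on the mirror side, and Theorem A gives the isomorphism. The left side does not involve the cones of $\Sigma'$, and the right side does not involve the cones of $\Sigma$. So neither depends on the cones of either fan. ∎
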